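\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{rk}[subsection]{Remark}
\newtheorem{ex}[subsection]{Example}
\newtheorem{question}[subsection]{Question}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[Abelian covers, Albanese dimension, Milnor fibers]
{Finite abelian covers, Albanese dimension, and Milnor fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the possible Albanese dimensions of cyclic covers of projective space
branched along a reduced hypersurface. For the plane, this problem goes back to
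de Franchis and Comessatti. We show that the Albanese dimension is at most $5$,
whatever the degree and the number of variables, and we use the Hesse pencil to
construct a Milnor fiber which attains this value. For an arbitrary abelian cover
of a rationally connected variety, we prove that Albanese dimension $a$ forces
degree at least $6^{a/5}$. This bound is also sharp.
\end{abstract}

\maketitle

\section{Introduction and statement of results} \label{sec:intro}

Let $Q\in \C[x_0,\dots,x_n]$ be a reduced form of degree $d$, where $n,d\ge 1$.
Its Milnor fiber $F=\{Q=1\}$ is a dense open subset of the normal hypersurface
$\{z^d=Q\}\subset \PP^{n+1}$, which is the $d$-fold cyclic cover of $\PP^n$
branched along $\{Q=0\}$. Let $Y(Q)$ be a smooth projective model of this cover.
Its irregularity has been much studied, following Zariski \cite{Z} and
Libgober \cite{L}. Our subject is its {\em Albanese dimension}. For a smooth
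projective variety $Y$, this is the dimension $a(Y)$ of the image of the Albanese map.

The problem of finding the Albanese dimension of cyclic covers is an old one.
De Franchis \cite{dF} proved that $a\le 1$ for double planes. Comessatti \cite{Co}
took up cyclic triple planes, for which $a=2$ is possible; see Catanese and
Ciliberto \cite{CC} for a modern account. Further plane curves having cyclic covers
with $a=2$ appear in the work of Kulikov \cite{Ku} and Tokunaga \cite{To}.
See also the recent preprint \cite{CLM}, on normal models of abelian surfaces in $\PP^3$.

In higher dimension, the only general bounds known to us are the obvious one,
$a\le n$, and the inequality $a\le d-1$, which follows from work of Alzati and
Pirola \cite{AP}. They leave open whether the Albanese dimension can be arbitrarily
large. In this note we solve the problem for every $n$.

\subsection{} \label{ss11}

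The answer turns out to be independent of $n$, as soon as $n\ge 5$.

\begin{thm}[Theorem \ref{thm:milnor} and Corollary \ref{cor:values}] \label{thma}
Fix $n\ge 1$. As $Q$ runs through the reduced forms in $n+1$ variables, the values
taken by $a(Y(Q))$ are exactly
\[
0,\ 1,\ \dots,\ \min(n,5).
\]
If $a(Y(Q))=5$, then the primitive sixth roots of unity are eigenvalues of the
monodromy on $H^1(F,\C)$.
\end{thm}

No assumption is made on the singularities of $Q$, or on its irreducible factors.
In particular, a normal hypersurface $\{z^d=Q\}$ never dominates an abelian variety
of dimension $6$ or more. The upper bound is derived in Section \ref{sec:milnor},
together with consequences for cup products on $F$ and for torus decompositions of $Q$.
There we also give an analog of de Franchis' theorem for the intermediate covers of
prime degree $p$: their Albanese dimension is at most $2$, if $p\ne 7$.
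A form with $a(Y(Q))=5$ is constructed in Section \ref{sec:example}.

\subsection{} \label{ss12}

The upper bound comes from a study of arbitrary abelian covers, carried out in
Section \ref{sec:covers}. For these, the linear bound of \cite{AP} on the degree
can be replaced by an exponential one.

\begin{thm}[Theorem \ref{thm:exp} and Corollary \ref{cor:values}] \label{thmb}
Let $Y$ be a Galois cover of a rationally connected complex variety, with finite
abelian group $G$ and arbitrary branching. Then
\[
|G|\ \ge\ 6^{\,a(Y)/5}.
\]
For every $k\ge 1$, equality holds for some cover of a rational variety with
$G=(\Z/6)^k$.
\end{thm}

The closest earlier work concerns the case when $Y$ is itself an abelian variety.
Koll\'ar and Larsen \cite{KL} describe when a finite quotient of such a variety is
uniruled or rationally connected, by means of the Reid--Tai condition. The idea of
estimating Reid--Tai sums through the rationality of the representation on $H^1$
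goes back to Tai \cite{Ta}.

In our situation, the Albanese image may be a singular subvariety of large
codimension. The eigenvalues carried by a maximal independent set of $1$-forms need
not be stable under Galois conjugation, and conjugation does not preserve
holomorphic forms. We get around this by multiplying the forms with their complex
conjugates, and applying Galois conjugation to the resulting non-zero cup product.
This is an equivariant version of Catanese's observation \cite{Ca} that the
cohomology ring determines the Albanese dimension. Each conjugate gives an
inequality on a rational curve in the base, and we take the average of these inequalities.

\section{Finite abelian covers} \label{sec:covers}

Throughout this section, $X$ is a smooth, rationally connected, complex projective
variety of dimension $n\ge 1$, and $G$ is a finite abelian group of order $m$.
A {\em $G$-cover} of $X$ is a generically finite, surjective morphism $\pi:Y\to X$,
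where $Y$ is smooth, connected and projective, together with an action of $G$ on $Y$
over $X$ which makes $\C(Y)$ a Galois extension of $\C(X)$ with group $G$.
By equivariant resolution, every such field extension comes from a $G$-cover.

We call holomorphic $1$-forms on $Y$ {\em independent} if their wedge product is not
identically zero. The birational invariant $a(Y)$ is the largest number of independent
holomorphic $1$-forms. An {\em eigenform}, with character $\chi:G\to\C^*$, is a
non-zero holomorphic $1$-form $\omega$ such that $g^*\omega=\chi(g)\omega$, for all
$g\in G$. Since eigenforms span $H^0(Y,\Omega^1_Y)$, one can always find $a(Y)$
independent eigenforms.

A rational form on the target of a dominant, generically finite map of smooth
projective varieties is holomorphic as soon as its pull-back is. Hence, forms
invariant under a subgroup $G'\subseteq G$ descend to holomorphic forms on any
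smooth projective model of $Y/G'$. As $H^0(X,\Omega^1_X)=0$, no eigenform has
trivial character.

Let $D_j$, $j\in J$, be the prime divisors of $X$ over which $\pi$ ramifies.
Near a point lying over a general point of $D_j$, there are local coordinates in which
\begin{equation} \label{eq:local}
\pi(t,x_2,\dots,x_n)=(t^{e_j},x_2,\dots,x_n), \qquad e_j\ge 2 .
\end{equation}
The inertia group is generated by the element $g_j$ which multiplies $t$ by
$\exp(2\pi i/e_j)$. Since $G$ is abelian, $g_j$ depends only on $D_j$.

Fix a {\em very free} curve on $X$, that is, a morphism $\gamma:\PP^1\to X$ such that
$\gamma^*T_X$ is a sum of line bundles of positive degree. Such a curve exists, and
its very free deformations pass through a general point of $X$; see
\cite[II.3 and IV.3]{Ko}. Consequently, the numbers
\[
\delta_j=\deg \gamma^*\OO_X(D_j)
\]
are non-negative. For a root of unity $\zeta=\exp(2\pi i\alpha)$, with $0\le\alpha<1$, set
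\[
\langle\zeta\rangle=\alpha \quad {\rm and}\quad \|\zeta\|=\min(\alpha,1-\alpha).
\]
Thus $\langle\zeta\rangle\ge\|\zeta\|=\|\zeta^{-1}\|$.

\begin{prop} \label{prop:degree}
Let $\omega_1,\dots,\omega_r$ be independent eigenforms, with characters
$\chi_1,\dots,\chi_r$, where $r\ge 1$. Then
\begin{equation} \label{eq:degree}
\sum_{j\in J}\delta_j\Big(1-\sum_{i=1}^r\langle\chi_i(g_j)\rangle\Big)>0 .
\end{equation}
\end{prop}

\begin{proof}
Put $s_j=\sum_i\langle\chi_i(g_j)\rangle$ and
$\Omega=\omega_1\wedge\dots\wedge\omega_r$. In the coordinates \eqref{eq:local},
with $x_1=t^{e_j}$, we may write
\[
\omega_i=u_{i1}\frac{dx_1}{x_1}+u_{i2}\,dx_2+\dots+u_{in}\,dx_n ,
\]
where the functions $u_{il}$ are holomorphic. The forms $dx_1/x_1,dx_2,\dots,dx_n$
are fixed by $g_j$, so $g_j^*u_{il}=\chi_i(g_j)u_{il}$. It follows that $u_{il}$
vanishes to order at least $e_j\langle\chi_i(g_j)\rangle$ along $\{t=0\}$.
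The factor $dx_1/x_1$ occurs at most once in each term of $\Omega$. Therefore,
as a rational section of $\pi^*\Omega^r_X$, the form $\Omega$ has order at least
$e_j(s_j-1)$ along $\{t=0\}$.

The tensor power $\Omega^{\otimes m}$ is $G$-invariant. It descends to a rational
section of $(\Omega^r_X)^{\otimes m}$, which has order at least $m(s_j-1)\in\Z$
along $D_j$, and no pole along any other prime divisor. We obtain in this way a
non-zero global section of
\[
\mathcal{E}=(\Omega^r_X)^{\otimes m}\otimes\OO_X\Big(\sum_j m(1-s_j)D_j\Big).
\]
After deforming $\gamma$, which does not change the numbers $\delta_j$, we may assume
that its pull-back to $\PP^1$ is non-zero. But $\gamma^*(\Omega^r_X)^{\otimes m}$
is a sum of line bundles of negative degree. So $H^0(\PP^1,\gamma^*\mathcal{E})\ne 0$
implies $\sum_j\delta_j(1-s_j)>0$.
\end{proof}

By itself, inequality \eqref{eq:degree} allows many independent forms, provided their
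eigenvalues are close to $1$. Galois conjugation will rule this out. For a set $S$ of
characters which is closed under inversion, denote by $r(S)$ the largest number of
independent eigenforms with characters in $S$.

\begin{lem} \label{lem:galois}
Let $k$ be an integer prime to $m$.

\medskip

\noindent (i) Let $\chi_1,\dots,\chi_a$ be the characters of $a=a(Y)$ independent
eigenforms. There are two systems, each consisting of $a$ independent eigenforms,
whose $2a$ characters are
$\chi_1^k,\chi_1^k,\dots,\chi_a^k,\chi_a^k$, up to reordering and up to inverting
some of them.

\medskip

\noindent (ii) If $S$ is closed under inversion and $S^k=\{\chi^k\mid\chi\in S\}$,
then $r(S^k)=r(S)$.
\end{lem}

\begin{proof}
We start with two facts from Hodge theory. First, if $\omega_1,\dots,\omega_r$ are
independent, then
\begin{equation} \label{eq:product}
[\omega_1]\cdots[\omega_r]\cdot[\overline{\omega}_1]\cdots[\overline{\omega}_r]\ne 0
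\quad {\rm in}\quad H^{2r}(Y,\C),
\end{equation}
as one sees by integrating against the $(n-r)$-th power of a K\"ahler form.
Second, a class in the eigenspace $H^1(Y,\C)_\chi$ is of the form
$[\omega']+[\overline{\omega''}]$, where $\omega'$ and $\omega''$ are either zero
or eigenforms, with characters $\chi$ and $\chi^{-1}$ respectively. Given a non-zero
product of classes from such eigenspaces, we may expand it and keep one non-zero term.
In that term, the holomorphic factors are independent, and so are the conjugates of
the antiholomorphic factors.

Choose a field automorphism $\sigma$ of $\C$ which raises the $m$-th roots of unity to
the power $k$. It acts on $H^*(Y,\C)=H^*(Y,\Q)\otimes\C$ through the second factor,
as a ring automorphism commuting with $G$. It maps $H^1(Y,\C)_\chi$ onto
$H^1(Y,\C)_{\chi^k}$.

To prove $(i)$, apply $\sigma$ to \eqref{eq:product}, with $r=a$. The result is a
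non-zero product of $2a$ classes, with characters $\chi_i^k$ and $\chi_i^{-k}$.
In a non-zero term of its expansion there are at most $a$ holomorphic factors and at
most $a$ antiholomorphic ones, by the definition of $a$. Hence there are exactly $a$
of each kind. The former, and the conjugates of the latter, are the required systems.

For $(ii)$, the same two facts show that $2r(S)$ is the largest length of a non-zero
product of classes in $\bigoplus_{\chi\in S}H^1(Y,\C)_\chi$. This length is
preserved by $\sigma$.
\end{proof}

Let $\theta(N)$ be the mean value of $\|\zeta\|$, taken over the primitive $N$-th
roots of unity. Note that $\theta(1)=0$.

\begin{lem} \label{lem:mean}
One has $\theta(6)=1/6$, and $\theta(N)\ge 1/5$ for all other $N\ge 2$.
\end{lem}

\begin{proof}
The sum of $\|\zeta\|$ over all $e$-th roots of unity is $e/4$ for $e$ even, and
$e/4-1/(4e)$ for $e$ odd. With $\varphi$ and $\mu$ the functions of Euler and
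M\"obius, inversion gives
\[
\varphi(N)\big(1-4\theta(N)\big)=\sum_{e\mid N,\ e\ {\rm odd}}\frac{\mu(N/e)}{e}\, .
\]
If $4$ divides $N$, the right side vanishes, and $\theta(N)=1/4$. Otherwise $N$ equals
$N'$ or $2N'$, with $N'$ odd, and the absolute value of the right side is
\[
\frac{1}{N'}\prod_{p\mid N'}(p-1)\le\frac{\varphi(N)}{N'}\, .
\]
Hence $\theta(N)\ge\frac14(1-1/N')\ge 1/5$, when $N'\ge 5$. The remaining values are
$\theta(2)=1/2$, $\theta(3)=1/3$ and $\theta(6)=1/6$.
\end{proof}

\begin{prop} \label{prop:average}
Assume $a=a(Y)>0$, and let $\chi_1,\dots,\chi_a$ be the characters of $a$ independent
eigenforms. Denote by $N_{ij}$ the order of $\chi_i(g_j)$. Then there is $j\in J$ such that
\begin{equation} \label{eq:average}
\sum_{i=1}^a\theta(N_{ij})<1 .
\end{equation}
\end{prop}

\begin{proof}
For $k\in(\Z/m)^*$, apply Proposition \ref{prop:degree} to both systems from
Lemma \ref{lem:galois}$(i)$, and add the two inequalities. Since $\delta_j\ge 0$ and
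$\langle\zeta^{\pm1}\rangle\ge\|\zeta\|$, we get
\[
\sum_{j\in J}\delta_j\Big(1-\sum_{i=1}^a\|\chi_i(g_j)^k\|\Big)>0 .
\]
The homomorphism $(\Z/m)^*\to(\Z/N_{ij})^*$ is onto. So, as $k$ varies,
$\chi_i(g_j)^k$ takes each primitive $N_{ij}$-th root of unity equally often.
Averaging over $k$ yields $\sum_j\delta_j\big(1-\sum_i\theta(N_{ij})\big)>0$,
and one of the summands must be positive.
\end{proof}

We can now prove the two upper bounds. The first one deals with cyclic covers which
are totally ramified over each component of the branch divisor.

\begin{thm} \label{thm:total}
Assume that $g_j$ generates $G$, for every $j\in J$. Then $a(Y)\le 5$. If equality
holds, some eigenform has a character of order $6$.
\end{thm}

\begin{proof}
We may suppose that $a(Y)>0$. In Proposition \ref{prop:average}, $N_{ij}$ is now the
order of $\chi_i$, which is at least $2$. By Lemma \ref{lem:mean}, each term in
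\eqref{eq:average} is at least $1/6$, so there are at most $5$ terms. If no $\chi_i$
has order $6$, each term is at least $1/5$, and there are at most $4$.
\end{proof}

\begin{thm} \label{thm:exp}
Every $G$-cover $Y$ of $X$ satisfies $|G|\ge 6^{\,a(Y)/5}$.
\end{thm}

\begin{proof}
We use induction on $m=|G|$. The claim is clear if $a=a(Y)$ is zero, and in particular
if $m=1$. Otherwise, take $j$ as in Proposition \ref{prop:average}, and let $c$ be the
number of indices $i$ with $\chi_i(g_j)\ne 1$. For these indices, $\theta(N_{ij})\ge 1/6$
by Lemma \ref{lem:mean}, and also $\theta(N_{ij})\ge 1/N_{ij}\ge 1/e_j$. Thus
\eqref{eq:average} gives $c\le 5$ and $c\le e_j-1$. The convex function $6^{x/5}$ agrees
with $1+x$ at $x=0$ and $x=5$, whence
\[
6^{c/5}\le 1+c\le e_j .
\]
The other $a-c$ eigenforms are invariant under the subgroup $G'$ generated by $g_j$.
They descend to independent forms on a $(G/G')$-cover of $X$. By induction,
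$6^{(a-c)/5}\le m/e_j$. Multiplying the two inequalities finishes the proof.
\end{proof}

\begin{rk} \label{rk:needed}
The ramification hypothesis in Theorem \ref{thm:total} cannot be dropped.
For distinct odd primes $p_1,\dots,p_k$, the product of the curves $x^{p_i}=y^2-1$
is a cyclic cover of $(\PP^1)^k$, and its Albanese dimension is $k$.
\end{rk}

\section{Milnor fibers} \label{sec:milnor}

We return to a reduced form $Q$ of degree $d$, with Milnor fiber $F$. Choose coordinates
so that $x_0$ does not divide $Q$. For a divisor $e$ of $d$, let $Y_e(Q)$ be a
$(\Z/e)$-cover of $\PP^n$ with function field
\[
\C(\PP^n)\big(\sqrt[e]{Q/x_0^d}\,\big).
\]
We may take $Y(Q)=Y_d(Q)$, and assume that it contains $F$ as an invariant open subset.
Let $g$ be the automorphism which multiplies the adjoined root by $\exp(2\pi i/e)$.
Since $Q$ is reduced, this root is a local equation of the ramification divisor, over
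a general point of any component of $\{Q=0\}$. There are no other branch divisors.
Hence
\begin{equation} \label{eq:inertia}
g_j=g \quad {\rm for\ all}\ j\in J .
\end{equation}

\begin{thm} \label{thm:milnor}
For any reduced form $Q$, one has $a(Y(Q))\le 5$. If equality holds, the primitive sixth
roots of unity are eigenvalues of the monodromy on $H^1(F,\C)$.
\end{thm}

\begin{proof}
By \eqref{eq:inertia}, Theorem \ref{thm:total} applies. For the second claim, note that
the geometric monodromy generates the covering group, that $H^1(Y(Q),\C)$ injects into
$H^1(F,\C)$, and that the set of eigenvalues is closed under complex conjugation.
\end{proof}

Write $H^1(F)_{\ne 1}$ for the sum of the monodromy eigenspaces in $H^1(F,\C)$ with
eigenvalue different from $1$.

\begin{cor} \label{cor:cup}
For $n\ge 2$, the cup product of any $11$ classes in $H^1(F)_{\ne 1}$ is zero.
\end{cor}

\begin{proof}
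When $n=2$, Dimca and Papadima \cite[Theorem 4.1]{DP} show that $H^1(F)_{\ne 1}$ is pure
of weight $1$. The same holds for $n>2$, because restriction to the Milnor fiber of a
general plane section is an injective, equivariant morphism of mixed Hodge structures
on $H^1$. So our classes come from $H^1(Y(Q),\C)$. There, a product of $11$ classes of
pure Hodge type contains $6$ factors of the same type, and it vanishes by
Theorem \ref{thm:milnor}.
\end{proof}

\begin{cor} \label{cor:torus}
Suppose that a reduced form $Q$ has decompositions $Q=A_i^{p_i}+B_i^{q_i}$, for
$i=1,\dots,6$, with $p_i\ge 2$ and $q_i\ge 3$, where $A_i$ and $B_i$ are forms of degrees
$d/p_i$ and $d/q_i$. Then the six functions $A_i^{p_i}/Q$ are algebraically dependent.
\end{cor}

\begin{proof}
The pair $(A_i,B_i)$ maps $F$ to the curve $x^{p_i}+y^{q_i}=1$, which has positive genus.
If the functions were independent, $F$ would dominate the product of these six curves.
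\end{proof}

For covers of prime degree, Lemma \ref{lem:galois}$(ii)$ leads to a stronger conclusion.
The case $p=2$ is the classical one.

\begin{thm} \label{thm:prime}
Let $p$ be a prime dividing $d$, and put $a=a(Y_p(Q))$. Then $a\le 1$ if $p=2$,
$a\le 3$ if $p=7$, and $a\le 2$ in all other cases.
\end{thm}

\begin{proof}
In view of \eqref{eq:inertia}, Proposition \ref{prop:degree} shows that the characters
of any independent eigenforms satisfy
\begin{equation} \label{eq:one}
\sum_i\|\chi_i(g)\|<1 .
\end{equation}
This settles the case $p=2$. Suppose now that $p$ is odd and $a\ge 3$.

Represent the group $\Gamma=(\Z/p)^*/\{\pm1\}$ by the odd integers $1,3,\dots,p-2$.
Give an eigenform the {\em label} $x\in\Gamma$ if its character satisfies
\[
\chi(g)=\exp\Big(\pm 2\pi i\,\frac{p-x}{2p}\Big), \quad {\rm so\ that}\quad
\|\chi(g)\|=\frac12-\frac{x}{2p}\, .
\]
Raising characters to the power $k$ multiplies labels by $k$. For $S\subseteq\Gamma$,
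let $r(S)$ be the largest number of independent eigenforms with labels in $S$.
By Lemma \ref{lem:galois}$(ii)$, $r(kS)=r(S)$, for all $k\in\Gamma$. If $x_1,\dots,x_a$
are the labels of $a$ independent eigenforms, then $r(kS)\ge\#\{i\mid x_i\in kS\}$.
Averaging over $k$, we find that
\begin{equation} \label{eq:stable}
r(S)\ge a\,|S|/|\Gamma| .
\end{equation}
In particular, every label occurs.

Let $y$ be the least label for which $r(\{1,3,\dots,y\})\ge 2$, and let $z$ be the least
label for which $r(\{1,3,\dots,z\})\ge 3$. There are three independent eigenforms with
labels $1,y,z$. Inequality \eqref{eq:one} gives $1+y+z>p$. Since $y+z$ is even,
$y+z-2\ge p-1$. On the other hand, the sets $S_1=\{x\mid x<y\}$ and $S_2=\{x\mid x<z\}$
have $r(S_1)\le 1$ and $r(S_2)\le 2$. So \eqref{eq:stable} gives
\[
y-1\le (p-1)/a \quad {\rm and}\quad z-1\le 2(p-1)/a .
\]
These inequalities force $a=3$ and $y-1=(p-1)/3$. Hence $|S_1|=(p-1)/6=|\Gamma|/3$,
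and $r(S_1)=1$.

If $p\ne 7$, then $|S_1|\ge 2$, and $S_1$ contains both $1$ and $3$. It follows that
$r(\{x,3x\})=1$, for every $x\in\Gamma$. Take $x=y-2=(p-4)/3$, the largest element of
$S_1$. Then $3x=p-4$ is a label outside $S_1$, and $r(S_1\cup\{3x\})=1$. This contradicts
\eqref{eq:stable}.
\end{proof}

\begin{ex} \label{ex:heron}
The value $2$ occurs for every odd prime $p$. Put $X_i=x_i^p$, and consider the union
of four Fermat curves given by
\[
Q=\prod(X_0\pm X_1\pm X_2)=(X_0^2+X_1^2-X_2^2)^2-4X_0^2X_1^2 .
\]
The function $u=(X_0^2+X_1^2-X_2^2)/(2X_0X_1)$ satisfies $4(u^2-1)=Q/(x_0x_1)^{2p}$.
It therefore lifts to a map from $Y_p(Q)$ onto the curve $v^p=4(u^2-1)$, of genus $(p-1)/2$.
Exchanging $x_1$ and $x_2$ gives a second such function. The two functions are the cosines
of two angles in a triangle with sides $X_0,X_1,X_2$, so they are algebraically independent.
\end{ex}

We have not been able to decide whether the exception in Theorem \ref{thm:prime} is needed.

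\begin{question} \label{q}
Is there a reduced form $Q$, of degree divisible by $7$, with $a(Y_7(Q))=3$?
\end{question}

\section{An extremal Milnor fiber} \label{sec:example}

In this section we construct a reduced form $Q$ in six variables such that $Y_6(Q)$
dominates $E^5$, where $E$ is the elliptic curve $\eta^2=4\xi^3-27$. As in the work of
Cogolludo-Agust\'{\i}n and Libgober \cite{CL} on plane curves, the maps to $E$ come from
rational points on a sextic twist of $E$.

We obtain such points from binary cubics. Let $b(s,t)=b_0s^3+b_1s^2t+b_2st^2+b_3t^3$
have discriminant $\Delta(b)$ and Hessian
\[
H=(b_1^2-3b_0b_2)s^2+(b_1b_2-9b_0b_3)st+(b_2^2-3b_1b_3)t^2 .
\]
There is a cubic covariant $C$, with coefficients polynomial in the $b_i$, satisfying the
classical syzygy
\begin{equation} \label{eq:syzygy}
C^2=4H^3-27\,\Delta(b)\,b^2 ;
\end{equation}
see \cite[Chapter 24]{Mo}. For a point $q$ of $\PP^1$, put
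\[
\psi(b,q)=\frac{H(q)^3}{\Delta(b)\,b(q)^2}\, .
\]
This quantity is unchanged by rescaling $b$ or $q$, and by linear changes of coordinates.
If $\Delta(b)\ne 0$, it is a non-constant function of $q$, as the case $b=s^3+t^3$ shows.

\begin{lem} \label{lem:point}
Let $b$ be a binary cubic over a field $K\supset\C$, and let $q\in K^2$. Assume that
$\Delta(b)=v^6$ and $b(q)=w^3$, with $v,w\in K^*$. Then $E$ has a $K$-point $(\xi,\eta)$
with $\xi^3=\psi(b,q)$.
\end{lem}

\begin{proof}
Take $\xi=H(q)/(vw)^2$ and $\eta=C(q)/(vw)^3$, and use \eqref{eq:syzygy}.
\end{proof}

We thus need a binary cubic which takes five cube values. It will be the restriction
to a line of a member of the Hesse pencil. Set $\rho=\exp(2\pi i/3)$. For
$\lambda\in\C^*$ with $\lambda^3\ne 1$, consider the smooth plane cubic defined by
\[
f_\lambda=\frac{x^3+y^3+z^3-3\lambda xyz}{1-\lambda^3}\, ,
\]
and the linear forms $T_k=\rho^kx+\rho^{2k}y+\lambda z$, for $k=0,1,2$. The usual
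factorization of $x^3+y^3+(\lambda z)^3-3\lambda xyz$ gives
\begin{equation} \label{eq:hesse}
f_\lambda=\frac{T_0T_1T_2}{1-\lambda^3}+z^3 .
\end{equation}
We single out three inflectional tangents, with equations
\[
\ell_1=T_0,\qquad \ell_2=T_1,\qquad \ell_3=\lambda x+y+z .
\]
By \eqref{eq:hesse} and the symmetry of $f_\lambda$,
\begin{equation} \label{eq:cubes}
f_\lambda=z^3 \ \ {\rm on}\ \ \{\ell_1\ell_2=0\}, \quad {\rm and}\quad
f_\lambda=x^3 \ \ {\rm on}\ \ \{\ell_3=0\}.
\end{equation}

Given a general triple $(\lambda,P_4,P_5)\in\C^*\times\PP^2\times\PP^2$, let $L$ be the
line through $P_4$ and $P_5$, and let $P_i=L\cap\{\ell_i=0\}$, for $i=1,2,3$. We get five
rational functions on $\C^*\times\PP^2\times\PP^2$,
\[
\psi_i=\psi(f_\lambda|_L,P_i),\qquad i=1,\dots,5 .
\]

\begin{lem} \label{lem:indep}
The functions $\psi_1,\dots,\psi_5$ are algebraically independent over $\C$.
\end{lem}

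\begin{proof}
The first three functions depend only on $(\lambda,L)$. When a general pair $(\lambda,L)$
is fixed, $P_4$ and $P_5$ move freely on $L$, and $\psi_4$ and $\psi_5$ are non-constant
functions of $P_4$ and $P_5$ respectively. So it is enough to show that
$\psi_1,\psi_2,\psi_3$ are independent, on the threefold of pairs $(\lambda,L)$.

We examine them along the divisor $\mathcal{D}$ where $L$ is tangent to $\{f_\lambda=0\}$.
A general vector $P=(x,y,z)$ lies on a unique member of the pencil, and its tangent line
gives a general point of $\mathcal{D}$. This line meets the cubic again at
\[
P'=\big(x(y^3-z^3),\ y(z^3-x^3),\ z(x^3-y^3)\big).
\]
Indeed, the differential of $f_\lambda$ at $P$ vanishes on $P'$, and
\[
f_\lambda(P')=(x^3-y^3)(y^3-z^3)(z^3-x^3)\,f_\lambda(P) .
\]
Using $-z^3=x^3+y^3-3\lambda xyz$, we compute
\begin{align*}
\ell_1(P')&=(x-y)\big[-xy(x+y)-z^3+\lambda z(x^2+xy+y^2)\big]\\
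&=(x-y)^3(x+y+\lambda z).
\end{align*}
The substitutions $(x,y,z)\mapsto(\rho x,\rho^2y,z)$ and $(x,y,z)\mapsto(y,z,x)$ preserve
$f_\lambda$ and commute with $P\mapsto P'$. Therefore $\ell_i(P')=h_i^3\,\ell_i(P)$, for
$i=1,2,3$, where
\[
h_1=x-y,\qquad h_2=\rho x-\rho^2y,\qquad h_3=y-z .
\]

Now $b=f_\lambda(sP'+tP)$ equals $\kappa s^2t$, for some $\kappa\ne 0$, and its Hessian is
$\kappa^2s^2$. The point $P_i$ is given by $t/s=-h_i^3$. At this point, $H^3/b^2$ takes the
finite, non-zero value $\kappa^4h_i^{-6}$, whereas $\Delta(b)=0$. We conclude that the
functions $1/\psi_1$, $\psi_2/\psi_1$, $\psi_3/\psi_1$ are regular at a general point of
$\mathcal{D}$, and that they restrict to
\[
0,\qquad (h_1/h_2)^6,\qquad (h_1/h_3)^6 .
\]
The linear forms $h_i$ are linearly independent, so the last two restrictions are
algebraically independent. A non-trivial polynomial relation among our three functions
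could be chosen not divisible by the first variable. Its restriction to $\mathcal{D}$
would then give a contradiction.
\end{proof}

By \eqref{eq:cubes}, the values of $f_\lambda$ at $P_1,P_2,P_3$ are cubes. To get the same
at $P_4$ and $P_5$, we parametrize the cubic surface $w^3=f_\lambda$. This must be done for
all $\lambda\in\C^*$, so that we can control every component of the discriminant.
Put $c_k=1-\rho^k\lambda$, and use the coordinates $U_k=T_k/c_k$ on the plane. Since
$c_0c_1c_2=1-\lambda^3$ and $T_0+T_1+T_2=3\lambda z$, equation \eqref{eq:hesse} becomes
\begin{equation} \label{eq:U}
f_\lambda(U)=U_0U_1U_2+z(U)^3, \quad {\rm where}\quad
z(U)=\frac{1}{3\lambda}\sum_kc_kU_k .
\end{equation}
We take \eqref{eq:U} as the definition of $f_\lambda$ when $\lambda^3=1$. In that case,
exactly one $c_k$ vanishes. Then $f_\lambda$ has degree one in the corresponding variable
$U_k$, with coprime coefficients. So $f_\lambda$ is irreducible, for every $\lambda\in\C^*$.

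Let $R=\{r\in\C^3\mid r_0r_1r_2=1\}\cong(\C^*)^2$. Define regular functions on
$\C^*\times R$ by
\[
Z=\sum_kc_kr_k,\qquad W=3\lambda+\sum_k\rho^kc_kr_k,\qquad u_k=r_k(W-\rho^kZ),
\]
and write $u(\lambda,r)=(u_0,u_1,u_2)$.

\begin{lem} \label{lem:param}
One has $f_\lambda(u(\lambda,r))=W^3$. For each $\lambda\in\C^*$, the vector $u(\lambda,r)$
vanishes only on a finite subset $B_\lambda$ of $R$, and it defines a dominant morphism
$u_\lambda:R\setminus B_\lambda\to\PP^2$.
\end{lem}

\begin{proof}
We have $\sum_kc_ku_k=WZ-Z(W-3\lambda)=3\lambda Z$, so $z(u)=Z$. Moreover,
$u_0u_1u_2=W^3-Z^3$. This proves the first claim.

The set $B_\lambda$ is defined by $Z=W=0$. At least two of the $c_k$ are non-zero, so these
equations define an affine line in $\C^3$. Since $R$ contains no line, $B_\lambda$ is finite.

Finally, take a vector $U$ with $U_0U_1U_2\ne 0$. Put $z=z(U)$, and choose $w$ with
$w^3=f_\lambda(U)$. Then $r_k=U_k/(w-\rho^kz)$ defines a point $r\in R$. At this point, the
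relation $\sum_kc_kU_k=3\lambda z$ reads $wZ=zW$. Hence $(Z,W)$ is a multiple of $(z,w)$, and
$u(\lambda,r)$ is a multiple of $U$. This multiple is non-zero, unless $r\in B_\lambda$.
In the latter case, $U$ lies in the span of $(r_k)_k$ and $(\rho^kr_k)_k$, for one of finitely
many $r$. Thus the image of $u_\lambda$ contains the complement of finitely many lines.
\end{proof}

On the $5$-dimensional torus $\T=\C^*\times R\times R$, with points $(\lambda,r,r')$, consider
the binary cubic
\begin{equation} \label{eq:b}
b(s,t)=f_\lambda\big(s\,u(\lambda,r)+t\,u(\lambda,r')\big).
\end{equation}
Its discriminant $\Delta$ is a regular function on $\T$, symmetric in $r$ and $r'$.

\begin{prop} \label{prop:reduced}
The function $\Delta$ is non-zero, and its divisor on $\T$ is non-empty and reduced.
\end{prop}

\begin{proof}
For each $\lambda\in\C^*$, a general line meets the irreducible cubic $\{f_\lambda=0\}$ in
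three distinct points. By Lemma \ref{lem:param}, $\Delta$ does not vanish identically on
$\{\lambda\}\times R\times R$. Consequently, a multiple component of its divisor would produce
a multiple component on $R\times R$, for general $\lambda$. A prime divisor of $R\times R$
dominates one of the two factors. By symmetry, it is therefore enough to prove that
$r\mapsto\Delta(\lambda,r,r')$ has a non-empty, reduced divisor, when $\lambda^3\ne 1$ and
$r'$ is general.

In this case, $U'=u(\lambda,r')$ represents a general point of the plane. Six distinct tangent
lines of the smooth cubic $\{f_\lambda=0\}$ pass through it, say $L_1,\dots,L_6$. The
discriminant of $f_\lambda(sU+tU')$ is a non-zero form of degree $6$ in $U$, vanishing on these
lines. So the divisor in question is $u_\lambda^*(L_1+\dots+L_6)$, away from the finite set
$B_\lambda$.

The critical locus of $u_\lambda$ has finitely many components. The image of each one is
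contained in at most finitely many tangent lines, because only finitely many tangents pass
through any given point. For general $U'$, none of these lines is among the $L_i$. Hence
$u_\lambda$ is \'etale at the general point of each component of $u_\lambda^{-1}(L_i)$, and
$u_\lambda^*L_i$ is reduced. These six divisors have no common component, since the fiber of
$u_\lambda$ over the general point $U'$ is finite. They are non-empty, since they contain $r'$.
\end{proof}

\begin{thm} \label{thm:five}
There is a reduced form $Q\in\C[x_0,\dots,x_5]$, of degree divisible by $6$, such that $Y_6(Q)$
dominates $E^5$. In particular, $a(Y_6(Q))=a(Y(Q))=5$.
\end{thm}

\begin{proof}
Identify $\T$ with $(\C^*)^5$, with coordinates $t_1,\dots,t_5$, and substitute
$t_i=(x_i/x_0)^6$ in the Laurent polynomial $\Delta$. The result can be written as $M^6Q$, where
$M$ is a Laurent monomial and $Q$ is a form in $x_0^6,\dots,x_5^6$ which is not divisible by any
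$x_i$. The substitution is a finite \'etale map of tori. By Proposition \ref{prop:reduced}, $Q$
is non-constant and reduced.

The function field $K$ of $Y_6(Q)$ contains $\C(\T)$, and $\Delta$ is a sixth power in $K$.
Regard \eqref{eq:b} as a cubic over $K$. Write $u=u(\lambda,r)$ and $u'=u(\lambda,r')$, and
consider the following vectors in $K^2$:
\[
q_i=\big(\ell_i(u'),-\ell_i(u)\big)\quad (i=1,2,3),\qquad q_4=(1,0),\qquad q_5=(0,1).
\]
Here, $\ell_i$, $x$ and $z$ are viewed as linear forms in $U$, with coefficients in $\C(\lambda)$.
Each $b(q_i)$ is a cube in $K$, by \eqref{eq:cubes} for $i\le 3$, and by Lemma \ref{lem:param}
for $i=4,5$.

The rational map $\T\dashrightarrow\C^*\times\PP^2\times\PP^2$ given by $(\lambda,u,u')$ is
dominant, again by Lemma \ref{lem:param}. So the values $b(q_i)$ are non-zero, and the elements
$\psi(b,q_i)\in K$, which are the pull-backs of the $\psi_i$, are algebraically independent by
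Lemma \ref{lem:indep}. Lemma \ref{lem:point} now provides five $K$-points of $E$ whose first
coordinates are algebraically independent. They define a dominant rational map from $Y_6(Q)$ to
$E^5$. The last assertion follows, since $Y(Q)$ dominates $Y_6(Q)$, and both have dimension $5$.
\end{proof}

\begin{cor} \label{cor:values}
(i) For $0\le a\le\min(n,5)$, there is a reduced form $Q$ in $n+1$ variables with $a(Y(Q))=a$.

(ii) For $k\ge 1$, there is a $(\Z/6)^k$-cover of $(\PP^5)^k$ with Albanese dimension $5k$.
\end{cor}

\begin{proof}
Let $Q_5$ be the form from Theorem \ref{thm:five}, and let $F_5$ be its Milnor fiber.

$(i)$ For $a=0$, take a linear form. For $a\ge 1$, restrict $Q_5$ to a general linear subspace
$V\subseteq\C^6$ of dimension $a+1$. The restriction is reduced. Its Milnor fiber $F_5\cap V$
meets the open set on which the map from $F_5$ to $E^5$ is \'etale, so its Albanese dimension is
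$a$. Viewing this form as a polynomial in $n+1$ variables multiplies the Milnor fiber by
$\C^{n-a}$, and does not change the Albanese dimension.

$(ii)$ Take the product of $k$ copies of $Y_6(Q_5)$.
\end{proof}

\begin{rk} \label{rk:credit}
$(i)$ For fixed $\lambda$, the first three maps to $E$ are defined on the $6$-fold cover of the
dual plane branched along the dual curve of $\{f_\lambda=0\}$. This is the sextic with nine
cusps, a classical source of irregular cyclic planes; see \cite{CL}.

\medskip

$(ii)$ Our example maps onto the quotient of $E^5$ by the diagonal action of $\Z/6$. Such
quotients are studied by Catanese, Oguiso and Verra \cite{COV}, who use cubic surfaces to prove
unirationality in dimension $4$. A parametrization of the quotient would not be enough for
Theorem \ref{thma}, since the resulting branch divisor could have multiple components.
This is the role of Proposition \ref{prop:reduced}.
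\end{rk}

\end{document}
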